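\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[pdfencoding=auto]{hyperref}

\newtheorem{thm}{Theorem}[section]
\numberwithin{equation}{section}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{con}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{Nahm's Equations and the Coprime Case of the Sen Conjecture}
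\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the coprime case of Sen's conjecture on the $L^2$ harmonic forms of the strongly centred $\mathrm{SU}(2)$ monopole moduli spaces, for every charge. No compactification and no asymptotic model of the metric is used. Two maximum principle arguments for Nahm's equations show that, outside a compact set, some explicit Hamiltonian flow of bounded distortion joins the identity to a non-trivial deck transformation. Averaging along these flows, as proposed by Segal and Selby, retracts the de Rham complex onto forms of compact support.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Framed $\mathrm{SU}(2)$ monopoles of charge $k$ on $\RR^3$ are parametrised by a complete hyperK\"ahler manifold $\cN_k$ of dimension $4k$ \cite{AH}. Translations and changes of framing give an isometric action of $\RR^3\times S^1$. The universal cover of the quotient is the space of \emph{strongly centred} monopoles, which we call $M$. It has dimension $4k-4$, and its deck group is the group $\ZZ_k$ of $k$-th roots of unity. We write $\alpha_\zeta$ for the action of $\zeta\in\ZZ_k$.

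All forms will be complex-valued. On a space of forms or of cohomology classes, a subscript $\ell$ selects the part on which $\alpha_\zeta^*=\zeta^\ell$ for all $\zeta$. In particular $\cH^i_{k,\ell}$ is this part of the space of $L^2$ harmonic $i$-forms on $M$. From S-duality, Sen was led to the following prediction.

\begin{con}[Sen \cite{Sen}; see also \cite{SS}]\leavevmode
\begin{enumerate}
\item[(S.1)] When $\gcd(k,\ell)=1$, the space $\cH^i_{k,\ell}$ has dimension one for $i=2k-2$ and is zero in all other degrees.
\item[(S.2)] When $\gcd(k,\ell)>1$, it is zero in every degree.
\end{enumerate}
\end{con}

Our result is (S.1), in the following form.

\begin{thm}\label{thm.main}
Suppose that $\gcd(k,\ell)=1$. Then the natural maps
\[
H^i_c(M)_\ell\longrightarrow \cH^i_{k,\ell}\longrightarrow H^i(M)_\ell
\]
are isomorphisms for all $i$. These spaces are isomorphic to $\CC$ if $i=2k-2$, and vanish otherwise.
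\end{thm}

Segal and Selby \cite{SS} computed the cohomology of $M$ and so showed that the predicted forms exist. They also explained how (S.1) would follow from suitable torus actions near infinity. Hitchin \cite{H2} proved vanishing outside the middle degree, and settled the case $k=2$.

Fritzsch, Kottke and Singer \cite[Theorems 1.2 and 6.1]{FKS} carried out the programme of Segal and Selby for all $k$. Their argument starts from a compactification of the moduli space as a manifold with corners, on which the metric has an expansion at every face. That compactification is announced in \cite[Theorem 1.4]{FKS}, with its proof left to a sequel which, to our knowledge, has not appeared. It is also a hypothesis in the treatment of $k=3$ by Kottke and Rochon \cite{KR}. For asymptotics of the metric in particular regions, see \cite{B2,B3,KS}.

We neither use nor prove the compactification theorem, and we make no claim about (S.2). The results about monopoles that we quote are listed in \S\ref{sec.prelim}. They are the descriptions of $\cN_k$ by Nahm data and by rational maps, and the boundedness of its curvature. The theorems of \cite{SS} and \cite{H2} are not needed.

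\subsection{Phase Rotations in Place of Asymptotics}

View a monopole as a rational map $p/q$. If a vertical line separates $j$ of the poles from the other $k-j$, we can rotate the phase of $p$ at one group of poles relative to the other. After a full turn we reach a deck transformation, and it acts non-trivially on the $\ell$-part when $\gcd(k,\ell)=1$. These flows, and their use to kill cohomology, come from \cite{SS}.

The difficulty is to control the flows in the monopole metric. The argument of \cite{FKS} uses actions by approximate isometries, but bounded distortion is enough. Our flow is Hamiltonian, and its Hamiltonian is the sum of the first $j$ poles. So it suffices to bound two derivatives of one holomorphic function. The poles are the eigenvalues of a Nahm matrix which is uniformly close to a normal matrix, and this bounds the first derivative. Elliptic regularity then bounds the second. Only the width of one gap enters, so we never need to know how the monopole decomposes on either side of it.

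After the preliminaries in \S\ref{sec.prelim}, we prove these estimates in \S\ref{sec.gaps}. We also show there that every monopole outside a compact set has a wide gap in one of the three coordinate directions. Theorem~\ref{thm.main} is deduced in \S\ref{sec.proof}.

\section{Geometric Preliminaries}\label{sec.prelim}

For $k=1$ the space $M$ is a point, so we assume $k\geq2$. The letter $C$ denotes constants that are independent of the monopole. Matrices carry the Hilbert--Schmidt norm. Facts (F1)--(F4) below are quoted from the literature; a convenient summary of (F1)--(F3) is \cite[\S3]{B3}. We use Hermitian Nahm matrices, obtained from the usual ones on multiplying by $\ii=\sqrt{-1}$.

\subsection{Nahm Data}

\begin{enumerate}
\item[(F1)] (\cite{H1,D}.) A point of $\cN_k$ is given, up to the action of $\mathrm{O}(k)$, by Hermitian $k\times k$ matrices $A_1(s),A_2(s),A_3(s)$, analytic in $s\in(0,2)$, and a unit vector $v\in\CC^k$. They satisfy $A_a(2-s)=A_a(s)^T$ and
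\[
A_1'=\ii[A_2,A_3],\qquad A_2'=\ii[A_3,A_1],\qquad A_3'=\ii[A_1,A_2].
\]
As $s\to0$ we have $A_a=J_a/s+O(1)$, where the $J_a$ act irreducibly and $[J_1,J_2]=\ii J_3$ cyclically. The vector $v$ has lowest weight: $J_1v=-\frac{k-1}2v$. The circle action changes only $v$, centred monopoles have $\tr A_a=0$, and rotations of $\RR^3$ rotate the triple $(A_1,A_2,A_3)$.

\item[(F2)] (\cite{N}.) The metric is a constant multiple of the $L^2$ metric on Nahm data modulo unitary gauge transformations. We need only this consequence, obtained by lifting paths horizontally. Along a smooth path $m_\tau$, the Nahm matrices can be conjugated by a unitary matrix depending on $(\tau,s)$ so that
\[
\sum_{a=1}^3\int_0^2|\partial_\tau A_a|^2\,\rd s\leq C|\partial_\tau m_\tau|^2 .
\]
\end{enumerate}

In terms of $\beta=A_2+\ii A_3$, Nahm's equations read
\begin{equation}\label{eq.nahm}
\beta'=[\beta,A_1],\qquad A_1'=\tfrac12[\beta^*,\beta].
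\end{equation}
In particular the eigenvalues $\lambda_1,\dots,\lambda_k$ of $\beta(s)$ do not depend on $s$. We shall twice use the following identity, valid for any orthogonal projection $E$:
\begin{equation}\label{eq.proj}
\tr\big(E[\beta,\beta^*]\big)=|E\beta(1-E)|^2-|(1-E)\beta E|^2 .
\end{equation}

\subsection{Rational Maps and the Metric}

Let $\xi$ be the solution of $\xi'=-A_1\xi$ with $s^{-(k-1)/2}\xi(s)\to v$ as $s\to0$. With a normalising constant $c\neq0$, put
\begin{equation}\label{eq.pq}
q(z)=\det\big(z-\beta(1)\big),\qquad p(z)=c\,\xi(1)^T\adj\big(z-\beta(1)\big)\,\xi(1).
\end{equation}

\begin{enumerate}
\item[(F3)] (\cite{D,AH}.) For one of its complex structures, \eqref{eq.pq} identifies $\cN_k$ biholomorphically with the space of pairs $(p,q)$ where $q$ is monic of degree $k$, $\deg p<k$, and the resultant $\cR=\prod_i p(\lambda_i)$ is non-zero. Where the $\lambda_i$ are distinct, the parallel holomorphic symplectic form is a constant multiple of
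\[
\omega=\sum_{i=1}^k\rd\log p(\lambda_i)\wedge\rd\lambda_i .
\]
In this description
\[
M=\Big\{(p,q):\ \sum\lambda_i=0,\ \cR=1\Big\},\qquad \alpha_\zeta(p,q)=(\zeta p,q).
\]

\item[(F4)] A finite cover of $\cN_k$ is the Riemannian product $M\times S^1\times\RR^3$, so that $M\subset\cN_k$ is a complete, totally geodesic hyperK\"ahler submanifold \cite{AH}. The sectional curvature of $\cN_k$, and hence of $M$, is bounded \cite[Corollary 4.2]{B4}.
\end{enumerate}

The curvature bound comes from O'Neill's formula and the Sobolev embedding on an interval. It involves no asymptotic analysis.

Finally, the cyclic permutation of the coordinate axes induces an isometry of $M/\ZZ_k$. Since $\mathrm{SO}(3)$ is connected, this lifts to an isometry $r$ of $M$ that commutes with $\ZZ_k$. It permutes $A_1,A_2,A_3$ cyclically.

\section{Gaps and Clusters}\label{sec.gaps}

\subsection{Two Estimates for Nahm's Equations}

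Put $I=[\frac12,\frac32]$. The first estimate is due to Bielawski (see the proof of \cite[Proposition 1.3]{B1}, and \cite[\S5]{B3}), and is a relative of Simpson's main estimate \cite{Si}. We include a proof.

\begin{lem}\label{lem.normal}
For $s\in I$, the matrix $\beta(s)$ is unitarily conjugate to $D+N$, with $D$ diagonal, $N$ strictly upper triangular and $|N|\leq C$.
\end{lem}

\begin{proof}
For any $s\in(0,2)$, Schur's theorem gives such a form $D+N$, and $\nu(s):=|\beta(s)|^2-\sum|\lambda_i|^2$ equals $|N|^2$. Apply \eqref{eq.proj} to the projection onto the first $j$ vectors of the triangularising basis. The last term vanishes, and summing over $0<j<k$ gives $\nu\leq k^{3/2}|[\beta,\beta^*]|$. By \eqref{eq.nahm},
\[
\nu'=2\tr\big(A_1[\beta^*,\beta]\big),\qquad \nu''=|[\beta^*,\beta]|^2+4|\beta'|^2\geq k^{-3}\nu^2 .
\]
On $|s-1|<\frac34$, the function $b(s)=24k^3\big(\frac9{16}-(s-1)^2\big)^{-2}$ satisfies $b''\leq k^{-3}b^2$, and it tends to infinity at both ends. At a positive maximum of $\nu-b$ we would have $(\nu-b)''\geq k^{-3}(\nu^2-b^2)>0$, which is impossible. Hence $\nu\leq b$, and $b$ is bounded on $I$.
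\end{proof}

The second estimate compares a solution with the model $J_a/s$. Maximum principles of this Toda type are familiar for Higgs bundles \cite{DL,LM}.

\begin{lem}\label{lem.proper}
On $M$ we have $\log|\xi(1)|\leq k|A_1(1)|$. Consequently, a subset of $M$ on which $A_1(1),A_2(1),A_3(1)$ are bounded is relatively compact.
\end{lem}

\begin{proof}
For $0\leq j\leq k$ set $\eta_j=\xi\wedge\beta\xi\wedge\dots\wedge\beta^{j-1}\xi$, with $\eta_0=1$. By \eqref{eq.nahm}, each $\beta^i\xi$ solves the same equation as $\xi$. So $\eta_j'=-A_1\eta_j$, where $A_1$ acts on $\Lambda^j\CC^k$ as a derivation.

Let $J_+=J_2+\ii J_3$. The vectors $J_+^iv$, $0\leq i<k$, are orthogonal, and $|J_+^jv|^2=j(k-j)|J_+^{j-1}v|^2$. As $s\to0$ we have $\beta^i\xi=s^{(k-1)/2-i}(J_+^iv+o(1))$. Thus $\eta_j$ is non-zero near $s=0$, hence everywhere, and the functions
\[
w_j=\log\frac{|\eta_j|}{c_j\,s^{j(k-j)/2}},\qquad c_j=\prod_{i<j}|J_+^iv|,
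\]
tend to $0$ as $s\to0$. Moreover $w_0=0$, and $w_k=0$ because $\tr A_1=0$.

Let $0<j<k$, and let $E_j$ be the orthogonal projection onto the span of $\xi,\dots,\beta^{j-1}\xi$. Then
\begin{equation}\label{eq.first}
(\log|\eta_j|)'=-\frac{\langle A_1\eta_j,\eta_j\rangle}{|\eta_j|^2}=-\tr(E_jA_1).
\end{equation}
Differentiate the middle expression. The terms not involving $A_1'$ have a non-negative sum, by the Cauchy--Schwarz inequality. Using \eqref{eq.nahm} and \eqref{eq.proj}, we get
\[
(\log|\eta_j|)''\geq-\tr(E_jA_1')\geq-\tfrac12|(1-E_j)\beta E_j|^2 .
\]
In the Gram--Schmidt basis obtained from $\xi,\beta\xi,\dots,\beta^{k-1}\xi$, the matrix $(1-E_j)\beta E_j$ has just one non-zero entry. Its modulus is
\[
\frac{|\eta_{j+1}|\,|\eta_{j-1}|}{|\eta_j|^2}=\frac{\sqrt{j(k-j)}}{s}\,e^{w_{j+1}+w_{j-1}-2w_j}.
\]
Therefore
\begin{equation}\label{eq.toda}
w_j''\geq\frac{j(k-j)}{2s^2}\Big(1-e^{2(w_{j+1}+w_{j-1}-2w_j)}\Big).
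\end{equation}

Put $w=\max_{0\leq j\leq k}w_j$. At a point where $w=w_j$ we have $w_j''\geq0$, by \eqref{eq.toda} if $0<j<k$ and trivially otherwise. So at every point $w$ is touched from below by a smooth function with non-negative second derivative there, and hence $w$ is convex. Choose $j$ with $w(1)=w_j(1)$. The tangent line of $w_j$ at $s=1$ then lies below $w$, and $w(0+)=0$. With \eqref{eq.first} this gives
\[
\log|\xi(1)|=w_1(1)\leq w(1)\leq w_j'(1)\leq k|A_1(1)|.
\]

By \eqref{eq.pq}, a bound on the $A_a(1)$ now bounds the coefficients of $p$ and $q$. Since $M$ is closed in the space $\CC^{2k}$ of coefficients, the last statement follows.
\end{proof}

\subsection{The Gap Functions}

Order the roots of $q$ so that their real parts $x_i=\Re\lambda_i$ are non-decreasing. For $0<j<k$ define the \emph{$j$-th gap}
\[
\delta_j=x_{j+1}-x_j\geq0 .
\]
It is a continuous, $\ZZ_k$-invariant function on $M$.

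\begin{prop}\label{prop.gaps}\leavevmode
\begin{enumerate}
\item[(a)] There is a smooth $\ZZ_k$-invariant function $f_j$ on $M$ with $|f_j-\delta_j|\leq C$ and $|\rd f_j|\leq C$. In particular,
\begin{equation}\label{eq.coarse}
|\delta_j(m)-\delta_j(m')|\leq C\big(1+\dist(m,m')\big).
\end{equation}
\item[(b)] For every $R$, the set where all the functions $\delta_j\circ r^a$, $0<j<k$, $a=0,1,2$, are at most $R$ is compact.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mu_1(s)\leq\dots\leq\mu_k(s)$ be the eigenvalues of $A_2(s)$. By Weyl's inequality, the ordered eigenvalues of a Hermitian matrix are $1$-Lipschitz functions of the matrix. Since $A_2=\frac12(\beta+\beta^*)$, Lemma~\ref{lem.normal} gives
\begin{equation}\label{eq.weyl}
|\mu_i(s)-x_i|\leq C\qquad(s\in I).
\end{equation}
The function $\int_I(\mu_{j+1}-\mu_j)\,\rd s$ is therefore within $C$ of $\delta_j$. It is Lipschitz on $M$, by (F2) and Weyl's inequality. Approximate it uniformly by a smooth function of bounded gradient \cite{GW} and average over $\ZZ_k$. This proves (a).

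If all $\delta_j\leq R$, then $|x_i|\leq kR$ because $\sum x_i=0$. So $A_2(1)$ is bounded, by \eqref{eq.weyl}. Applying this at $r(m)$ and $r^2(m)$ bounds $A_1(1)$ and $A_3(1)$ as well. The set in (b) is closed, so it is compact by Lemma~\ref{lem.proper}.
\end{proof}

On the open set $U_j=\{\delta_j>0\}$ the first $j$ roots are distinct from the others. Hence
\[
H_j=\lambda_1+\dots+\lambda_j
\]
is a holomorphic function on $U_j$.

\begin{prop}\label{prop.ham}
There is $R_0>0$ such that $|\rd H_j|+|\nabla\rd H_j|\leq C$ on $W_j=\{\delta_j>R_0\}$.
\end{prop}

\begin{proof}
First suppose $\delta_j>1$. Let $\Gamma$ be the boundary of the union of the discs of radius $\frac12$ about $\lambda_1,\dots,\lambda_j$. Its length is at most $k\pi$, and its distance from every root is at least $\frac12$. For $z\in\Gamma$ and $s\in I$, Lemma~\ref{lem.normal} bounds the resolvent of $\beta(s)$, since
\[
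(z-D-N)^{-1}=\sum_{n=0}^{k-1}\big((z-D)^{-1}N\big)^n(z-D)^{-1}.
\]
For each $s$ we have $2\pi\ii\,H_j=\oint_\Gamma z\tr(z-\beta(s))^{-1}\,\rd z$. Differentiate along a path represented as in (F2), and integrate by parts in $z$:
\[
|\partial_\tau H_j|=\frac1{2\pi}\Big|\oint_\Gamma\tr\big((z-\beta(s))^{-1}\partial_\tau\beta(s)\big)\,\rd z\Big|\leq C|\partial_\tau\beta(s)|\qquad(s\in I).
\]
Integrating over $I$ and using (F2), we find $|\rd H_j|\leq C$ on $\{\delta_j>1\}$.

By \eqref{eq.coarse} we can choose $R_0$ so that the unit ball about any $m\in W_j$ lies in $\{\delta_j>1\}$. On this ball $H_j-H_j(m)$ is bounded by $C$. It is harmonic, because it is holomorphic and $M$ is K\"ahler. Pull it back by $\exp_m$ to a ball in $T_mM$ whose radius depends only on the curvature bound (F4). The pulled-back metric has bounded curvature, and its injectivity radius near the origin is bounded below. It therefore has harmonic coordinates on a ball of uniform size, with uniform $C^{1,1/2}$ bounds \cite{JK}. The interior Schauder estimate now gives $|\nabla\rd H_j|(m)\leq C$.
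\end{proof}

\section{Proof of the Sen Conjecture, Coprime Case}\label{sec.proof}

From now on $\gcd(k,\ell)=1$. We write $\Omega_\ell$ for the $\ell$-part of the complex of all smooth forms on $M$.

\subsection{Rotating a Cluster}

On $U_j$ we have a factorisation $q=q_1q_2$ into coprime monic polynomials, where $q_1$ has roots $\lambda_1,\dots,\lambda_j$. Define $\varphi_t(p,q)=(p_t,q)$, where $p_t$ is the polynomial of degree less than $k$ with
\begin{equation}\label{eq.flow}
p_t\equiv e^{2\pi\ii t(1-j/k)}p\pmod{q_1},\qquad p_t\equiv e^{-2\pi\ii tj/k}p\pmod{q_2}.
\end{equation}
The resultant is unchanged, since $j(1-j/k)=(k-j)j/k$. So $\varphi_t$ is a smooth, complete flow on $U_j$. It fixes $q$ and commutes with $\ZZ_k$, and
\[
\varphi_1=\alpha_\zeta,\qquad\zeta=e^{-2\pi\ii j/k}.
\]
As $0<j<k$ and $\gcd(k,\ell)=1$, we have $\zeta^\ell\neq1$. Let $X$ be the generator of the flow, and define an operator on the $\ell$-part of the smooth forms on $U_j$ by
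\[
h_ju=\frac1{\zeta^\ell-1}\int_0^1\varphi_t^*(\iota_Xu)\,\rd t .
\]
Cartan's formula and $\varphi_1^*u=\zeta^\ell u$ give
\begin{equation}\label{eq.homotopy}
\rd h_j+h_j\rd=1 .
\end{equation}
The operator $h_j$ is also defined on any open subset of $U_j$ cut out by conditions on $q$ alone, such as $W_j$. It preserves compactness of supports in such a subset.

\begin{lem}\label{lem.bounded}
On $W_j$, the operator $h_j$ is bounded in the $L^2$ norm, and $\supp h_ju$ lies within distance $C$ of $\supp u$.
\end{lem}

\begin{proof}
By (F3) and \eqref{eq.flow}, where the roots are distinct we have
\[
\iota_X\omega=2\pi\ii\Big(\rd H_j-\frac jk\sum_{i=1}^k\rd\lambda_i\Big)=2\pi\ii\,\rd H_j\qquad\text{on }M.
\]
By continuity this holds on all of $U_j$. The form $\omega$ is parallel and non-degenerate on $M$, so Proposition~\ref{prop.ham} gives $|X|+|\nabla X|\leq C$ on $W_j$. Thus for $|t|\leq1$ the diffeomorphism $\varphi_t$ of $W_j$ moves points by at most $C$. By Gronwall's inequality, its differential and the differential of its inverse are uniformly bounded. Both claims follow.
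\end{proof}

\subsection{Retraction to Compact Supports}

\begin{prop}\label{prop.retract}
There is an operator $K$ of degree $-1$ on $\Omega_\ell$ which is bounded in $L^2$ and preserves compactness of supports, such that
\[
P=1-\rd K-K\rd
\]
maps every form in $\Omega_\ell$ to a form of compact support.
\end{prop}

\begin{proof}
Compose the function $f_j$ of Proposition~\ref{prop.gaps} with a cut-off function of one variable. This gives a smooth $\ZZ_k$-invariant function $\chi_j\colon M\to[0,1]$ with bounded gradient, supported in $W_j$, and equal to $1$ on $\{\delta_j>R_1\}$ for some $R_1$. Put $K_j=\chi_jh_j$, extended by zero. By \eqref{eq.homotopy},
\[
P_j:=1-\rd K_j-K_j\rd=(1-\chi_j)-\rd\chi_j\wedge h_j .
\]
By Lemma~\ref{lem.bounded}, both $K_j$ and $P_j$ are bounded in $L^2$ and enlarge supports by a distance at most $C$. Moreover $\supp P_ju\subset\{\delta_j\leq R_1\}$ for every $u\in\Omega_\ell$.

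Conjugating by $r^*$ and $(r^2)^*$ gives operators with the same properties for the functions $\delta_j\circ r$ and $\delta_j\circ r^2$. Relabel the resulting $n=3(k-1)$ functions and pairs of operators as $\delta_i$, $K_i$, $P_i$, for $1\leq i\leq n$, and set
\[
K=\sum_{i=1}^nP_1\cdots P_{i-1}K_i .
\]
This operator is bounded in $L^2$. It enlarges supports by a bounded distance, so it preserves compactness of supports, $M$ being complete. Each $P_i$ commutes with $\rd$, so
\[
\rd K+K\rd=\sum_{i=1}^nP_1\cdots P_{i-1}(1-P_i)=1-P_1\cdots P_n .
\]
Thus $P=P_1\cdots P_n$. For each $i$, the support of $Pu$ lies within distance $nC$ of $\{\delta_i\leq R_1\}$. By \eqref{eq.coarse}, all the $\delta_i$ are bounded on $\supp Pu$. This set is therefore compact, by Proposition~\ref{prop.gaps}(b).
\end{proof}

\subsection{The Cohomology}

The next lemma is the coprime case of the calculation of Segal and Selby \cite{SS}. It follows at once from \eqref{eq.homotopy}.

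\begin{lem}\label{lem.top}
The space $H^i_c(M)_\ell$ is isomorphic to $\CC$ for $i=2k-2$, and is zero otherwise.
\end{lem}

\begin{proof}
Let $Z\subset M$ be the closed submanifold $\{q=z^k\}$. Outside $Z$ the roots of $q$ are not all equal. So $M\setminus Z$ is covered by the sets $U_j$ together with their analogues for the imaginary parts of the roots, on which \eqref{eq.flow} and \eqref{eq.homotopy} apply equally well. Every intersection $V$ of these sets is cut out by conditions on $q$, so $H^*_c(V)_\ell=0$ by \eqref{eq.homotopy}. The Mayer--Vietoris sequence gives $H_c^*(M\setminus Z)_\ell=0$, and hence $H^*_c(M)_\ell\cong H^*_c(Z)_\ell$.

On $Z$ the condition $\cR=1$ reads $p(0)^k=1$. Thus $Z$ consists of $k$ copies of $\CC^{k-1}$, which $\ZZ_k$ permutes simply transitively. So $H^*_c(Z)$ is the regular representation of $\ZZ_k$, placed in degree $2k-2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
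Since $M$ is complete, its $L^2$ harmonic forms are closed and coclosed. By the usual cut-off argument, they are orthogonal to $\rd\gamma$ whenever $\gamma$ is smooth and $\gamma,\rd\gamma\in L^2$. Orthogonal projection and passage to the de Rham class therefore define maps
\[
H^i_c(M)_\ell\xrightarrow{\ \sigma\ }\cH^i_{k,\ell}\xrightarrow{\ \rho\ }H^i(M)_\ell .
\]

The composite $\rho\sigma$ is the map induced by inclusion, as in \cite[Lemma 1.4]{SS}. Indeed, let $u$ be closed and compactly supported. By the Hodge--Kodaira decomposition \cite{dR}, $u-\sigma u$ is an $L^2$ limit of differentials of compactly supported forms. It therefore pairs to zero with every closed form of compact support, and so is exact by Poincar\'e duality.

By Proposition~\ref{prop.retract}, $P$ is a chain homotopy inverse to the inclusion of the compactly supported forms in $\Omega_\ell$. Hence $\rho\sigma$ is an isomorphism.

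It remains to show that $\rho$ is injective. Let $u\in\cH^i_{k,\ell}$ and suppose that $u=\rd\gamma$ with $\gamma\in\Omega_\ell$. Then
\[
u=Pu+\rd Ku=\rd(P\gamma+Ku).
\]
Here $P\gamma$ has compact support and $Ku\in L^2$. So $u$ is orthogonal to itself, and $u=0$.

Thus $\rho$ and $\sigma$ are both isomorphisms, and Lemma~\ref{lem.top} gives the dimensions.
\end{proof}

\begin{rmk}
Coprimality was used only to ensure that $\zeta^\ell\neq1$ for every $0<j<k$. If $\gcd(k,\ell)=d>1$, this fails when $j$ is a multiple of $k/d$. The argument gives no control across those gaps, which is why it does not reach (S.2).
\end{rmk}

\end{document}
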